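\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\A}{\mathcal A}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\ab}{ab}

\begin{document}

\title{Imbalancedness and partial mixing in substitutive systems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Balancedness produces eigenvalues. This paper shows that, for substitutions, the imbalancedness created by an expanding Galois conjugate produces mixing. We consider a primitive substitution, on any finite alphabet, whose expansion factor is neither a Pisot number nor a Salem number. We prove that its subshift, and each of its tiling flows, is topologically mixing as soon as it is weakly mixing. Kenyon, Sadun and Solomyak had obtained this on two letters. We prove in fact that the system is partially mixing: for some $\alpha>0$ and all measurable sets $A,B$, one has $\liminf_{|t|\to\infty}\mu(A\cap T_{-t}B)\geq\alpha\mu(A)\mu(B)$. We deduce a dichotomy between balancedness and mixing for a family of dendric subshifts, a rigidity result for self-joinings, and partial mixing for translation flows of pseudo-Anosov type with such dilatations.
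\end{abstract}

\section{Introduction}\label{sec:intro}

A subshift is \emph{balanced} on a word $v$ if the numbers of occurrences of $v$ in two factors of equal length differ by a bounded amount. This combinatorial property has a spectral meaning. In a minimal subshift, it says that the centered indicator function of the cylinder $[v]$ is a coboundary, and then the frequency of $v$ is an additive eigenvalue. Berth\'e and Cecchi Bernales \cite{BC} used this link in both directions. They proved that a dendric subshift which is balanced on letters is balanced on all factors, and they gave criteria for the imbalancedness of substitutions. See \cite{BCE,EPS} for recent developments. Balancedness thus rules out every form of mixing. We are concerned here with the converse question: how much mixing is forced by imbalancedness?

For a primitive substitution, the growth of the imbalances is governed by the eigenvalues of its matrix \cite{Ada03,Ada04}. Let $\theta$ be the Perron eigenvalue, also called the expansion factor. If $\theta$ has another Galois conjugate outside the closed unit disk, that is, if $\theta$ is neither a Pisot number nor a Salem number, then the imbalances grow like a power of the length. (Integers larger than $1$ count as Pisot numbers.)

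The two ends of the mixing hierarchy are well understood for substitutions. Weak mixing is characterized by arithmetic conditions \cite{Host,FMN,Sol,CS}, and strong mixing never occurs \cite{DK}. Much less is known in between. Dekking and Keane \cite{DK} showed that topological mixing is possible. Kenyon, Sadun and Solomyak \cite{KSS} proved that, on two letters, topological mixing is equivalent to weak mixing when the second eigenvalue has modulus larger than $1$. When this eigenvalue has modulus $1$ the equivalence may fail. Their proof is an intermediate value argument for the Parikh vectors of factors. It is specific to two letters, and the case of larger alphabets was left open.

The situation is similar for interval exchanges. They are never strongly mixing \cite{Kat}, topologically mixing ones have been constructed in \cite{Cha,CF}, and mild mixing is known for certain linearly recurrent ones \cite{Rob}. For the substitutions considered here, Bufetov and Solomyak \cite{BS} obtained a logarithmic modulus of continuity for the spectral measures of the self-similar flow; see \cite{MS} for the Salem case. Such estimates control correlations on average over time, and do not exclude infinitely many exceptional times.

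We obtain a lower bound for correlations that holds at every large time.

\begin{theorem}\label{theo:main}
Let $\sigma$ be a primitive substitution whose expansion factor is neither a Pisot number nor a Salem number. Consider either its subshift (then $t\in\Z$) or its tiling flow with arbitrary positive tile lengths (then $t\in\R$), with its invariant probability measure $\mu$. The following are equivalent.
\begin{enumerate}
\item The system is weakly mixing.
\item The system is topologically mixing.
\item The system is partially mixing: there exists $\alpha>0$ such that, for all measurable sets $A,B$,
\[
\liminf_{|t|\to\infty}\mu(A\cap T_{-t}B)\geq\alpha\,\mu(A)\,\mu(B).
\]
\end{enumerate}
\end{theorem}

By \cite{DK}, one cannot have $\alpha=1$ for the subshift. Partial mixing is a strong conclusion: it implies mild mixing, and it fails for Chacon's original transformation \cite{FK}. To our knowledge, it is new even on two letters. The hypothesis involves only $\theta$, so the matrix may be reducible and may have other eigenvalues of any modulus. We do not treat Pisot and Salem expansion factors; see Remark~\ref{rem:scope}.

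The proof relies on a uniform non-rigidity property, which holds with or without weak mixing. We let $\|x\|$ stand for the distance from a real number $x$ to $\Z$.

\begin{theorem}\label{theo:nonrigid}
Let $\sigma$ be as in Theorem~\ref{theo:main}. Let $g$ be a square-integrable function on one of its tiling flows, whose spectral measure $\nu_g$ is continuous. Then
\[
\lim_{\delta\to0}\ \limsup_{|r|\to\infty}\ \nu_g\{\xi\in\R:\|r\xi\|\leq\delta\}=0 .
\]
\end{theorem}

Here are two consequences. The first one complements the theorem of \cite{BC} on dendric subshifts.

\begin{corollary}\label{cor:dendric}
Let $\sigma$ be a primitive substitution on a prime number of letters, whose matrix has an irreducible characteristic polynomial and whose subshift is dendric. Then either the subshift is balanced on all factors, or it is balanced on no non-empty factor and is both partially and topologically mixing.
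\end{corollary}

\begin{corollary}\label{cor:joinings}
Let $\sigma$ be as in Theorem~\ref{theo:main}, with a weakly mixing subshift $(X_\sigma,\mu,T)$. There exists $J$ such that, in every ergodic joining of $J$ copies of the subshift, some two coordinates are either independent or related by a power of $T$. In particular, the powers of $T$ have finite index in its measure-theoretic centralizer.
\end{corollary}

The paper is organized as follows. Section~\ref{sec:def} fixes the notation. Section~\ref{sec:cubes} is combinatorial. We show there that imbalancedness forces the Parikh vectors of factors of almost equal lengths to contain Hilbert cubes of any dimension, and that these cubes account for a definite proportion of the positions. Section~\ref{sec:spectral} is spectral and arithmetic. It proves Theorem~\ref{theo:nonrigid} by means of Evertse's theorem on sums of $S$-units, and deduces that averaging over a large cube destroys correlations. The two parts are combined in Section~\ref{sec:mixing}, which ends with examples.

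\section{Basic definitions}\label{sec:def}

\subsection{Substitutions and tiling flows}

Let $\A$ be an alphabet with $d$ letters. The \emph{Parikh vector} $\ab(w)\in\Z^{\A}$ of a word $w$ lists the numbers of occurrences of the letters in $w$. For $h\in\C^{\A}$ we write $h(w)=h\cdot\ab(w)$. Let $\sigma$ be a primitive substitution on $\A$, with matrix $M_\sigma$ and expansion factor $\theta$. Its subshift $(X_\sigma,T)$ is minimal and uniquely ergodic \cite{Que}, and the factors of its elements are called \emph{legal} words.

Unless otherwise stated, we assume that $\theta$ has a Galois conjugate $\beta\neq\theta$ with $|\beta|>1$, and we fix such a $\beta$. All the conjugates of $\theta$ are eigenvalues of $M_\sigma$, so that
\[
1<|\beta|<\theta .
\]
Since $\theta$ is irrational, $X_\sigma$ is aperiodic.

We also fix a letter $a_0$ and a word $\omega$ beginning with $a_0$ such that $\omega a_0$ is legal. Replacing $\sigma$ by a power changes neither the systems nor the hypothesis. We thus assume that $\omega a_0$ occurs in $\sigma(c)$ for every letter $c$.

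\medskip
\noindent{\bf Tiling flows.} Let $h\in\R^\A$ be a positive vector. We let $Y_h$ denote the set of tilings of $\R$ by labelled closed intervals such that a tile with label $a$ has length $h(a)$ and the sequence of labels belongs to $X_\sigma$. Two tilings are close if, after a small translation, they coincide on a large interval around the origin. The space $Y_h$ is compact, and the flow $T_ty=y-t$ is minimal and uniquely ergodic. Its invariant probability measure is denoted by $\mu$. For $h=(1,\dots,1)$ one has $Y_h=X_\sigma\times[0,1)$, and integer times act by the shift on the first coordinate.

\medskip
\noindent{\bf Supertiles.} By recognizability \cite{Mos}, the tiles of $y\in Y_h$ are grouped in a unique way into \emph{supertiles of level $m$}. A supertile with label $a$ reads $\sigma^m(a)$ and has length $h_m(a)=h(\sigma^m(a))\asymp\theta^m$. The labels of the supertiles of level $m$ again form an element of $X_\sigma$. An \emph{occurrence of a word $b$ at level $m$} is a sequence of consecutive supertiles of level $m$ whose labels read $b$. Positions in such an occurrence are measured from its left end.

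A bounded Borel function on $Y_h$ is \emph{of level $m$} if it depends only on the label of the supertile of level $m$ containing the origin, and on the position of the origin in this supertile. It is then of level $m'$ for all $m'\geq m$. Such functions are dense in $L^2(\mu)$, and the conditional expectations $f_m$ of a bounded function $f$ on the successive levels converge to $f$ in $L^2(\mu)$.

\begin{lemma}\label{lem:occ}
For every legal word $b$ there exists $c_b>0$ with the following property. Let $m\geq0$, let $J\subset[0,h_m(b)]$ be a Borel set, and let $\Psi\geq0$ be a Borel function on $Y_h$. Assume that $\Psi(y)=\psi(q)$ whenever the origin of $y$ has position $q\in J$ in an occurrence of $b$ at level $m$. Then
\[
\int\Psi\,d\mu\geq c_b\,\theta^{-m}\int_J\psi(q)\,dq .
\]
\end{lemma}

\begin{proof}
There exists $L$ such that $b$ occurs in every legal word of length $L$. Every tiling thus splits into blocks of $L$ supertiles of level $m$, each of length $O(L\theta^m)$ and each containing an occurrence of $b$. We conclude by Birkhoff's theorem.
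\end{proof}

\subsection{Spectral measures and mixing}

We write $e(x)=e^{2\pi ix}$. The \emph{spectral measure} of $f\in L^2(Y_h,\mu)$ is the finite measure $\nu_f$ on $\R$ such that $\langle f\circ T_t,f\rangle=\int e(t\xi)\,d\nu_f(\xi)$. A system is \emph{weakly mixing} if all the functions with zero mean have a continuous spectral measure, that is, if it has no non-constant eigenfunction. It is \emph{topologically mixing} if, for all non-empty open sets $U$ and $V$, one has $U\cap T_{-t}V\neq\emptyset$ for $|t|$ large. Eigenfunctions of $X_\sigma$ and of $Y_h$ can be chosen continuous \cite{Host,CS}.

The constants implied by $O(\cdot)$, $\lesssim$ and $\asymp$ may depend on $\sigma$, $\beta$, $\omega$ and $h$. In Section~\ref{sec:spectral} they may also depend on a fixed function $f$.

\section{Imbalancedness and cubes}\label{sec:cubes}

\subsection{The limit discrepancy function}

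Let $\ell$ be a positive left eigenvector of $M_\sigma$ for $\theta$, with entries in $\Z[\theta]$ and at least equal to $1$. Let $\ell'$ be its image under the field embedding $\theta\mapsto\beta$. Then $\ell(\sigma(a))=\theta\ell(a)$ and $\ell'(\sigma(a))=\beta\ell'(a)$. Moreover,
\begin{equation}\label{eq:galois}
\ell\cdot v=0\iff\ell'\cdot v=0\qquad(v\in\Z^\A).
\end{equation}

The substitution acts on $Y_\ell$: one dilates a tiling by $\theta$ and subdivides its tiles. For $y\in Y_\ell$ and $k\geq0$, the tiling $\theta^{-k}\sigma^k(y)$ refines $y$. We call its tiles the \emph{tiles of depth $k$} of $y$.

There is a unique continuous function $\Phi_y\colon\R\to\C$, with $\Phi_y(0)=0$, whose increment over any tile of depth $k$ and label $a$ is $\beta^{-k}\ell'(a)$. Indeed, these increments are consistent under subdivision, and summing a geometric series shows that they define a uniformly continuous function on the set of endpoints. This is the scaling limit of the discrepancy studied in \cite{DKT,Ada04,Buf}. The construction gives the following properties.
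\begin{itemize}
\item If $J$ is an interval of length $O(\theta^{-k})$, then $\diam\Phi_y(J)=O(|\beta|^{-k})$, uniformly in $y$.
\item Up to an additive constant, the restriction of $\Phi_y$ to a tile depends only on its label.
\item One has $\Phi_{\sigma(y)}(\theta u)=\beta\,\Phi_y(u)$.
\end{itemize}
In particular, $y\mapsto\Phi_y$ is continuous for locally uniform convergence.

The next lemma expresses that imbalances occur everywhere and at all scales.

\begin{lemma}\label{lem:isolation}
There exists $R\geq1$ such that, for all $y\in Y_\ell$ and $0<|s|\leq\theta$, the function $u\mapsto\Phi_y(u+s)-\Phi_y(u)$ is constant on no interval of length $R|s|$.
\end{lemma}

\begin{proof}
We may assume $s>0$. Suppose first that the function equals a constant $c$ on $[0,\infty)$. Then $\Phi_y(u)-cu/s$ is bounded on $[0,\infty)$. This half-line contains supertiles of all levels $n$ with a given label $a$. Hence $\beta^n\ell'(a)-(c/s)\theta^n\ell(a)$ is bounded in $n$. This is impossible, since $\ell'(a)\neq0$ and $1<|\beta|<\theta$.

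The pairs $(y,s)\in Y_\ell\times[1,\theta]$ for which the function is constant on $[0,R]$ form a compact set. These sets decrease as $R$ grows and have an empty intersection, so one of them is empty. Translating $y$ gives the lemma for $s\in[1,\theta]$. For $s<1$, apply this case to $\sigma^k(y)$ and $\theta^ks\in[1,\theta]$.
\end{proof}

\subsection{Active windows}

We now fix a tiling $y\in Y_\ell$, once and for all, and we write $\Phi=\Phi_y$. For $\tau\in[1,\theta]$ we set
\[
\Theta(u)=\Phi(u+\tau)-\Phi(u).
\]
All the constants of this section are independent of $\tau$. The \emph{window} of depth $k$ and center $u$ is the interval $J=[u-\theta^{-k},u+\theta^{-k}]$. It is called \emph{active} if $\diam\Theta(J)\geq c_0|\beta|^{-k}$, where $c_0$ is given by the following lemma.

\begin{lemma}\label{lem:active}
There exist $c_0,C_0>0$ such that the following holds.
\begin{enumerate}
\item If an interval $J$ contains the center of no active window of depth $k$, then $\diam\Theta(J)\leq C_0|\beta|^{-k}$.
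\item If $\Theta$ is constant on no neighborhood of $u$, then $u$ is the center of active windows of arbitrarily large depths.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $s_0=1/(2R\theta)$. The pairs $(z,z')\in Y_\ell^2$ such that $\Phi_{z'}-\Phi_z$ is constant on $[-1,1]$ form a compact set $\mathcal S$. By compactness, there exists $c_0>0$ with the following property. If the image of $[-1,1]$ under $\Phi_{y_2}-\Phi_{y_1}$ has diameter less than $c_0$, then $(y_1,y_2)$ coincides on $[-2,2]$ with $(z-r,z'-r')$, for some $(z,z')\in\mathcal S$ and some $|r|,|r'|\leq s_0/2$. In this case $\Phi_{y_2}(\,\cdot+r-r')-\Phi_{y_1}$ is constant on $[-3/4,3/4]$.

Suppose that the window of depth $k$ and center $u$ is not active. We apply this property to $y_1=\sigma^k(y-u)$ and $y_2=\sigma^k(y-u-\tau)$. We obtain a number $s_k(u)$, with $|s_k(u)|\leq s_0\theta^{-k}$, such that
\begin{equation}\label{eq:shift}
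\Phi(\,\cdot+\tau+s_k(u))-\Phi\quad\text{is constant on }\bigl[u-\tfrac34\theta^{-k},\,u+\tfrac34\theta^{-k}\bigr].
\end{equation}
Suppose that $|s|,|s'|\leq s_0\theta^{-k}$, and that both $\Phi(\,\cdot+\tau+s)-\Phi$ and $\Phi(\,\cdot+\tau+s')-\Phi$ are constant on a common interval of length $\theta^{-k-1}$. This length is at least $R|s-s'|$, so Lemma~\ref{lem:isolation} gives $s=s'$.

In the situation of the first assertion, $s_k$ is therefore locally constant on $J$, hence equal to a constant $s$. By \eqref{eq:shift}, $\Theta(u)$ differs on $J$ by a constant from $\Phi(u+\tau)-\Phi(u+\tau+s)$, which is $O(|\beta|^{-k})$.

For the second assertion, assume that the windows of center $u$ are inactive for all large $k$. Then $s_k(u)=s_{k+1}(u)$ for all large $k$. Since $s_k(u)$ tends to $0$, it vanishes for $k$ large, and \eqref{eq:shift} shows that $\Theta$ is constant near $u$.
\end{proof}

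Let $I$ be a tile of depth $k$. Its \emph{collar} is the sequence of tiles of depth $k$ which meet $I+\tau$. Since tiles are closed, $I+\tau$ lies in the interior of the collar. The \emph{type} of $I$ is the pair $(a,b)$, where $a$ is the label of $I$ and $b$ is the word read on the collar. Types belong to a finite set which depends neither on $k$ nor on $\tau$.

Let $V(I)\in\Z^\A$ be the Parikh vector of the sequence of tiles of depth $k$ going from $I$ (included) to the first tile of the collar (excluded). After dilation by $\theta^k$, the position of the left end of $I+\tau$ in the collar is
\begin{equation}\label{eq:offset}
s(I)=\theta^k\tau-\ell\cdot V(I)\in\bigl(0,\ \ell(b)-\ell(a)\bigr).
\end{equation}
The increment of $\Phi$ between the left ends of $I$ and of its collar is $\beta^{-k}\ell'\cdot V(I)$. Hence, for some constant $C_1$,
\begin{equation}\label{eq:V}
\bigl|\beta^{-k}\,\ell'\cdot V(I)-\Theta(u)\bigr|\leq C_1|\beta|^{-k}\qquad(u\in I).
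\end{equation}

\begin{lemma}\label{lem:interval}
There exists $\gamma>0$ such that, for each $\tau\in[1,\theta]$, the interval $[0,R\theta]$ contains an open interval $J_\tau$ of length $2\gamma$ in which $\Theta$ is nowhere locally constant.
\end{lemma}

\begin{proof}
Call a value of $\Theta$ \emph{flat} if $\Theta$ takes it on a whole interval of positive length. We first bound the number of flat values. Given finitely many distinct flat values and a large $k$, choose tiles $I_1,I_2,\dots$ of depth $k$ on which $\Theta$ takes these values identically. By \eqref{eq:V}, the numbers $\ell'\cdot V(I_j)$ are distinct. By \eqref{eq:galois} and \eqref{eq:offset}, so are the numbers $s(I_j)$.

Suppose that $I_i$ and $I_j$ have the same type $(a,b)$. Let $\Phi_a$ and $\Phi_b$ be the functions carried by the patches $a$ and $b$, placed with their left ends at $0$. Both $\Phi_b(\,\cdot+s(I_i))-\Phi_a$ and $\Phi_b(\,\cdot+s(I_j))-\Phi_a$ are constant on $[0,\ell(a)]$, and so is their difference. Since $\ell(a)\geq1$, Lemma~\ref{lem:isolation} gives $|s(I_i)-s(I_j)|>1/R$. There are finitely many types and the $s(I_j)$ are bounded. The number of flat values is thus at most a constant $N$.

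By Lemma~\ref{lem:isolation} and by compactness in $\tau$, the connected set $\Theta([0,R\theta])$ has diameter at least a constant $c_1>0$. It therefore contains a point at distance at least $c_1/(4N+4)$ from all the flat values. Since $\Phi$ is uniformly continuous, $\Theta$ avoids the flat values on a subinterval whose length is bounded below independently of $\tau$.
\end{proof}

\subsection{Cubes}

A \emph{$K$-cube} is a family $(I_\epsilon)_{\epsilon\in\{0,1\}^K}$ of distinct tiles, with the same depth and the same type, such that
\[
V(I_\epsilon)=V_0+\epsilon_1v_1+\dots+\epsilon_Kv_K
\]
for some vectors $V_0,v_1,\dots,v_K\in\Z^\A$ with $\ell\cdot v_j\neq0$ for all $j$. The $v_j$ are the \emph{edges} of the cube. We build cubes by repeated use of the pigeonhole principle, as in Hilbert's cube lemma.

\begin{lemma}\label{lem:cube}
For every $K\geq0$ there exist an integer $p_K$ and a finite set $\mathcal V_K\subset\Z^\A$ such that every active window of depth $k$ contains a $K$-cube of depth $k+p_K$ with edges in $\mathcal V_K$.
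\end{lemma}

\begin{proof}
For $K=0$, it suffices to choose $p_0$ so that every window of depth $k$ contains a tile of depth $k+p_0$.

Assume the lemma for $K$, and let $J$ be an active window of depth $k$. Let $p$ be a large integer, and set $k'=k+p$ and $\eta=C_2|\beta|^{-k'}$. Here $C_2>\max(C_0,C_1)$ is a constant such that $\Theta$ maps each window of depth $k'$ onto a set of diameter at most $\eta$.

Fix $u_0\in J$. The continuous function $D=|\Theta-\Theta(u_0)|$ takes on $J$ all the values between $0$ and $c_0|\beta|^{-k}/2$. Let $j\geq0$ be an integer with $(5j+1)\eta\leq c_0|\beta|^{-k}/2$. Then $D$ maps some subinterval of $J$ onto $[5j\eta,(5j+1)\eta]$. By Lemma~\ref{lem:active}, this subinterval contains the center of an active window $J_j$ of depth $k'$.

On $J_j$ one has $(5j-1)\eta\leq D\leq(5j+2)\eta$. The windows $J_j$ are thus pairwise disjoint, and the values of $\Theta$ on two of them differ by at least $2\eta$. At most two of them contain an endpoint of $J$, and the other ones are contained in $J$. Their number tends to infinity with $p$, uniformly in $J$ and $\tau$.

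Each $J_j$ contains a $K$-cube of depth $k'+p_K$ with edges in $\mathcal V_K$. If $p$ is large enough in terms of $K$, then two of these cubes lie in $J$ and have the same type and the same list of edges. Let $v_{K+1}$ be the difference of their vectors $V_0$. By \eqref{eq:V},
\[
|\beta|^{-k'-p_K}\,|\ell'\cdot v_{K+1}|\geq2\eta-2C_1|\beta|^{-k'}>0 .
\]
By \eqref{eq:galois}, $\ell\cdot v_{K+1}\neq0$, and the union of the two cubes is a $(K+1)$-cube. Finally, $v_{K+1}$ is the difference of the Parikh vectors of two sequences of $O(\theta^{p+p_K})$ tiles, one joining two tiles in $J$ and the other one joining their collars. It thus belongs to a finite set depending only on $K$.
\end{proof}

The point of the next statement is that $\gamma$ does not depend on $K$.

\begin{proposition}\label{prop:cubes}
For every $\tau\in[1,\theta]$ and every $K$, there is a finite family of $K$-cubes whose tiles lie in $[0,R\theta]$, have pairwise disjoint interiors, and have total length at least $\gamma$.
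\end{proposition}

\begin{proof}
Let $O$ be a non-empty open subset of $J_\tau$. By Lemmas~\ref{lem:active} and~\ref{lem:interval}, each point of $O$ is the center of arbitrarily small active windows. By Vitali's covering theorem, finitely many disjoint active windows contained in $O$ cover half of $O$ in measure. By Lemma~\ref{lem:cube}, each of them contains a $K$-cube, which fills a proportion of the window bounded below in terms of $K$ only.

We start with $O=J_\tau$, remove the tiles of these cubes, and repeat the operation on the remaining open set. Its measure decreases geometrically, so half of $J_\tau$ is covered after finitely many steps.
\end{proof}

\section{Non-rigidity of spectral measures}\label{sec:spectral}

We now return to arbitrary positive lengths $h$. We set $\lambda_m=h_m(\omega)$ and, for $\xi\in\R$ and $i\leq n$,
\[
E_\xi(i,n)=\sum_{i\leq m<n}\|\xi\lambda_m\|^2 .
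\]
Note that $E_{\xi-\xi'}\leq2E_\xi+2E_{\xi'}$. We first show that a large value of $E_\xi$ costs spectral mass. We then show that $E_\xi$ and $E_{\xi'}$ cannot both be small over the scales at which $\xi$ and $\xi'$ separate. Theorem~\ref{theo:nonrigid} will follow by combining these two facts.

\subsection{Loss of spectral mass}

Let $f$ be a function of level $m_0$. Inequality \eqref{eq:decay} below is a form of the estimate for twisted sums of Bufetov and Solomyak \cite{BS}. We combine it with the large sieve inequality \cite{MV}: if the real numbers $\xi_j$ are $\theta^{-i}$-separated and $I$ is an interval, then, for $F\in L^2(I)$,
\begin{equation}\label{eq:sieve}
\sum_j\Bigl|\int_IF(u)e(-\xi_ju)\,du\Bigr|^2\lesssim(|I|+\theta^i)\int_I|F(u)|^2\,du .
\end{equation}

\begin{lemma}\label{lem:mass}
There exists $c>0$ with the following property. Let $m_0\leq i\leq n$ and $\Lambda\in\R$. Let $S\subset\R$ be a Borel set such that $E_\xi(i,n)\geq\Lambda$ for all $\xi\in S$. Assume that any two points of $S$ at distance at most $\theta^{-i}$ are at distance at most $\theta^{-n}$. Then
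\[
\nu_f(S)\lesssim e^{-c\Lambda}.
\]
\end{lemma}

\begin{proof}
We may assume that $S\neq\emptyset$ and $\Lambda\geq0$. For $m\geq m_0$, let $F_{m,a}(q)$ be the value of $f$ when the origin has position $q$ in a supertile of level $m$ and label $a$. Set
\[
Q_m(\xi)=\max_{a\in\A}\ \frac1{h_m(a)}\Bigl|\int_0^{h_m(a)}F_{m,a}(q)\,e(-\xi q)\,dq\Bigr| .
\]
An integral of level $m+1$ is a sum of integrals of level $m$ multiplied by phases. Every word $\sigma(a)$ contains $\omega a_0$. Two terms of the sum thus come from the letter $a_0$ and differ by the factor $e(-\xi\lambda_m)$. Since $|1+e(x)|\leq2-8\|x\|^2$ and $h_m(a_0)\asymp h_{m+1}(a)$, we get
\begin{equation}\label{eq:decay}
Q_{m+1}(\xi)\leq\exp(-c\|\xi\lambda_m\|^2)\,Q_m(\xi)
\end{equation}
for some constant $c$, which we take in $(0,\log\theta)$.

Let $(\xi_j)$ be a maximal family of points of $S$ at mutual distances larger than $\theta^{-i}$. Every point of $S$ lies within $\theta^{-i}$, hence within $\theta^{-n}$, of some $\xi_j$. Let $L=\theta^n/2$. One has $|\int_0^Le((\xi-\xi_j)u)\,du|\geq2L/\pi$ when $|\xi-\xi_j|\leq\theta^{-n}$. The spectral theorem then gives
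\begin{equation}\label{eq:fejer}
\nu_f(S)\lesssim\theta^{-2n}\int\sum_j\Bigl|\int_0^Lf(T_uz)\,e(-\xi_ju)\,du\Bigr|^2d\mu(z).
\end{equation}

For each tiling $z$, we split $[0,L]$ into two end pieces of length $O(\theta^i)$ and $O(1)$ supertiles of each level $m\in[i,n]$. By \eqref{eq:sieve}, the end pieces contribute $O(\theta^{2i})$ to the sum over $j$. One has $E_{\xi_j}(i,m)\geq\Lambda-(n-m)/4$. By \eqref{eq:decay}, the integral over the supertiles has modulus
\[
\lesssim\sum_{m=i}^n\theta^mQ_m(\xi_j)\leq\theta^nQ_i(\xi_j)\,e^{-c\Lambda}\sum_{m=i}^n\bigl(e^{c/4}/\theta\bigr)^{n-m}\lesssim\theta^nQ_i(\xi_j)\,e^{-c\Lambda}.
\]
By \eqref{eq:sieve} again, $\sum_jQ_i(\xi_j)^2\lesssim1$. Hence \eqref{eq:fejer} yields $\nu_f(S)\lesssim\theta^{2(i-n)}+e^{-2c\Lambda}$. We conclude by using $\Lambda\leq(n-i)/4$.
\end{proof}

\subsection{Separation of frequencies}

We use the following consequence of the Subspace Theorem. In a number field $\mathbb K$, the absolute values $|\cdot|_v$ are normalized so that the product formula holds, with $|x|_v=|x|$ at real places and $|x|_v=|x|^2$ at complex places.

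\begin{theorem}[Evertse {\cite[Theorem 2]{Eve}}]\label{theo:evertse}
Let $\Sigma$ be a finite set of places of $\mathbb K$ containing the infinite ones. Let $v_0\in\Sigma$, $r\geq1$ and $\varepsilon>0$. There exists $C>0$ such that, for all algebraic integers $x_0,\dots,x_r\in\mathbb K$ with no vanishing non-empty subsum,
\[
|x_0+\dots+x_r|_{v_0}\ \prod_{k=0}^r\prod_{v\in\Sigma}|x_k|_v\ \geq\ C\,\max_k|x_k|_{v_0}\ \mathsf X^{-\varepsilon},
\]
where $\mathsf X$ is the largest modulus of a conjugate of one of the $x_k$.
\end{theorem}

We apply it to exclude expansions with few non-zero digits, in the spirit of \cite{CZ,BE}. Let $\chi(X)=\sum_{j=0}^d\chi_jX^j$ be the characteristic polynomial of $M_\sigma$, so that $\sum_j\chi_j\lambda_{m+j}=0$. Given $\xi\in\R$, let $A_m$ be an integer nearest to $\xi\lambda_m$, and define the \emph{digits}
\[
\rho_m=\sum_{j=0}^d\chi_jA_{m+j}=\sum_{j=0}^d\chi_j\,(A_{m+j}-\xi\lambda_{m+j}).
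\]
They are bounded integers. With $\delta_0=1/\sum_j|\chi_j|$, one has
\begin{equation}\label{eq:digit}
\rho_m\neq0\ \Longrightarrow\ \|\xi\lambda_{m+j}\|\geq\delta_0\ \text{ for some }j\in[0,d].
\end{equation}

For a root $\zeta$ of $\chi$, write $\chi(X)/(X-\zeta)=\sum_{j<d}q_j(\zeta)X^j$, where the $q_j$ are integer polynomials which do not depend on $\zeta$. Set
\[
B_m(\zeta)=\sum_{j<d}q_j(\zeta)A_{m+j}\in\Z[\zeta],\qquad C_\zeta=\sum_{j<d}q_j(\zeta)\lambda_j .
\]
The recurrence for $(\lambda_m)$ gives $\sum_jq_j(\zeta)\lambda_{m+j}=C_\zeta\zeta^m$. Therefore
\begin{equation}\label{eq:B}
B_{m+1}(\zeta)=\zeta B_m(\zeta)+\rho_m,\qquad B_m(\zeta)=\xi C_\zeta\zeta^m+O(1).
\end{equation}
Moreover $C_\theta=\chi'(\theta)\lim\theta^{-m}\lambda_m\neq0$, because $\theta$ is a simple root. We fix $\kappa\in(0,1)$ such that $|\beta|^{1+\kappa}\leq\theta$.

\begin{lemma}\label{lem:separation}
For every $\Lambda>0$ there exists $N_0$ such that, if $\theta^{-i-1}<|\xi|\leq\theta^{-i}$ and $N_0\leq N\leq\kappa i$, then
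\[
E_\xi(i,i+N)\geq\Lambda\log N .
\]
\end{lemma}

\begin{proof}
Let $D$ be the degree of $\theta$. Fix an integer $H\geq2$ with $|\beta|^{H-1}\geq\theta^{2D+2}$. We claim that for every $K$ there exists $n_0$ such that, if $n\geq n_0$ and $Hn\leq\kappa i$, then more than $K$ digits $\rho_m$ with $i+n\leq m<i+Hn$ are non-zero.

Suppose that at most $K$ of them are non-zero, with $n$ large. By \eqref{eq:B},
\begin{equation}\label{eq:sum}
B_{i+Hn}(\beta)=x_0+\sum_{i+n\leq m<i+Hn}\rho_m\,\beta^{\,i+Hn-1-m},\qquad x_0=\beta^{(H-1)n}B_{i+n}(\beta).
\end{equation}
The left-hand side is $O(\theta^{-i}|\beta|^{(1+\kappa)i}+1)=O(1)$.

Again by \eqref{eq:B}, one has $|B_{i+n}(\theta)|\asymp\theta^n$ for $n$ large, and all the conjugates of this number are $O(\theta^n)$. So $B_{i+n}(\beta)$ is a non-zero algebraic integer whose norm is $O(\theta^{Dn})$ and whose modulus is $\gtrsim\theta^{-Dn}$. It follows that
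\begin{equation}\label{eq:x0}
|x_0|\gtrsim|\beta|^{(H-1)n}\theta^{-Dn}\geq\theta^{(D+2)n}.
\end{equation}

Under the embedding $\beta\mapsto\theta$, the term $x_0$ has modulus $\asymp\theta^{Hn}$. The moduli of the other terms of \eqref{eq:sum} add up to $O(\theta^{(H-1)n})$. Hence, for $n$ large, no subsum containing $x_0$ vanishes. Among the subsums which contain $x_0$ and are equal to the whole sum, choose one with the fewest terms, say $x_0+\dots+x_r$. It has no vanishing non-empty subsum, and $r\leq K$. Moreover $r\geq1$, by \eqref{eq:x0}.

We apply Theorem~\ref{theo:evertse} in $\mathbb K=\Q(\beta)$ with $\varepsilon=1/H$. The set $\Sigma$ consists of the infinite places and of the places dividing $\beta$, and $v_0$ is given by the inclusion $\mathbb K\subset\C$. Since $\prod_{v\in\Sigma}|\beta|_v=1$, the product $\prod_{v\in\Sigma}|x_k|_v$ is $O(\theta^{Dn})$ for $k=0$ and $O(1)$ for $k\geq1$. Also $\mathsf X=O(\theta^{Hn})$. With \eqref{eq:x0}, we obtain
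\[
\theta^{Dn}\geq C_K\,\theta^{(D+2)n}\,\theta^{-n}
\]
for some $C_K>0$ which does not depend on $n$, $i$ and $\xi$. This is false for $n$ large, and the claim is proved.

If $N\leq\kappa i$ is large in terms of $K$, then $[i,i+N-d)$ contains at least $\log N/(2\log H)$ of the disjoint intervals $[i+H^sn_0,\,i+H^{s+1}n_0)$, $s\geq0$. By the claim and by \eqref{eq:digit},
\[
E_\xi(i,i+N)\geq\frac{\delta_0^2\,K}{2(d+1)\log H}\,\log N .
\]
Since $K$ is arbitrary and $H$ does not depend on it, the lemma follows.
\end{proof}

\subsection{Averages over cubes}

We keep the function $f$ of level $m_0$, and we let $\nu$ stand for the continuous part of $\nu_f$.

\begin{lemma}\label{lem:quiet}
For every $\Lambda_0>0$,
\[
\lim_{P\to\infty}\ \limsup_{j\to\infty}\ \nu\{\xi:E_\xi(j,j+P)\leq\Lambda_0\}=0 .
\]
\end{lemma}

\begin{proof}
Let $\Lambda=2/c$, where $c$ comes from Lemma~\ref{lem:mass}. Let $N_0$ be given by Lemma~\ref{lem:separation} for the constant $5\Lambda$. We enlarge it so that $\Lambda\log N_0\geq\Lambda_0$. Take $P\geq N_0$, take $i_0\geq\max(m_0,N_0/\kappa)$, and take $j>i_0$. Set
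\[
n=j+P,\qquad n'=n-N_0,\qquad G=\{\xi:E_\xi(j,n)\leq\Lambda_0\}.
\]

For $i_0\leq i\leq n'$, let $N(i)=\min(\lfloor\kappa i\rfloor,n-i)$, which is at least $N_0$. We say that $\xi$ is \emph{quiet at $i$} if
\[
E_\xi(i,i+N(i))\leq\Lambda\log N(i).
\]
If $\xi$ and $\xi'$ are both quiet at $i$, then $E_{\xi-\xi'}(i,i+N(i))\leq4\Lambda\log N(i)$. By Lemma~\ref{lem:separation}, $|\xi-\xi'|$ does not belong to $(\theta^{-i-1},\theta^{-i}]$. Consequently:
\begin{equation}\label{eq:unique}
\text{if $\xi,\xi'$ are quiet at all of $i,\dots,n'$ and $|\xi-\xi'|\leq\theta^{-i}$, then $|\xi-\xi'|\leq\theta^{-n'}$.}
\end{equation}

Every point of $G$ is quiet at all the indices in $[j,n']$. For $i_0\leq i<j$, let $G_i$ be the set of $\xi\in G$ for which $i$ is the largest index at which $\xi$ is not quiet. Let $G_*$ be the rest of $G$.

For $\xi\in G_i$, one has $i+N(i)\leq n$ and $E_\xi(n',n)\leq\Lambda_0$. Hence
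\[
E_\xi(i+1,n')\geq\Lambda\log N(i)-\Lambda_0-1 .
\]
By \eqref{eq:unique}, Lemma~\ref{lem:mass} applies to $G_i$ between the levels $i+1$ and $n'$. It gives $\nu(G_i)\lesssim e^{c\Lambda_0}N(i)^{-2}$. Therefore
\[
\sum_{i_0\leq i<j}\nu(G_i)\lesssim e^{c\Lambda_0}\Bigl(\sum_{i\geq i_0}\lfloor\kappa i\rfloor^{-2}+\sum_{k>P}k^{-2}\Bigr)\lesssim e^{c\Lambda_0}\Bigl(\frac1{i_0}+\frac1P\Bigr).
\]

By \eqref{eq:unique}, $G_*$ meets each interval of length $\theta^{-i_0}$ in a set of diameter at most $\theta^{-n'}$. Since $\nu$ is finite and continuous, $\nu(G_*)$ tends to $0$ when $j\to\infty$ with $i_0$ and $P$ fixed. We conclude by letting $j$, then $i_0$, and then $P$ tend to infinity.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:nonrigid}]
We first prove the statement for the measure $\nu$. Fix $\Lambda_0$ and $P$, and let $\delta\leq\theta^{-P-1}/4$. For $|r|$ large, define $j$ by $\theta^{-j}\leq1/(2|r|)<\theta^{1-j}$, and let $Z=\{\xi:\|r\xi\|\leq\delta\}$. Two points of $Z$ at distance at most $\theta^{-j}$ are at distance at most $2\delta/|r|\leq\theta^{-j-P}$. By Lemma~\ref{lem:mass},
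\[
\nu(Z)\leq O(e^{-c\Lambda_0})+\nu\{\xi:E_\xi(j,j+P)\leq\Lambda_0\}.
\]
We choose $\Lambda_0$ large, and then $P$ large. By Lemma~\ref{lem:quiet}, the right-hand side is then as small as we wish for all large $|r|$.

Now let $g$ have a continuous spectral measure. Given $\varepsilon>0$, choose a function $f$ of some level with $\|f-g\|_2\leq\varepsilon$. The projection of $f$ on the orthogonal complement of the eigenfunctions is still within $\varepsilon$ of $g$, and its spectral measure is $\nu$. Thus $\nu_g(Z)^{1/2}\leq\nu(Z)^{1/2}+\varepsilon$ for every Borel set $Z$, and the theorem follows.
\end{proof}

\begin{corollary}\label{cor:average}
Let $g$ have a continuous spectral measure and let $\varepsilon>0$. There exist $K$ and $r_0$ such that, whenever $|r_1|,\dots,|r_K|\geq r_0$,
\[
\Bigl\|\,2^{-K}\sum_{\epsilon\in\{0,1\}^K}g\circ T_{\epsilon_1r_1+\dots+\epsilon_Kr_K}\Bigr\|_2\leq\varepsilon .
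\]
\end{corollary}

\begin{proof}
The square of the norm is $\int\prod_j\cos^2(\pi r_j\xi)\,d\nu_g(\xi)$. By Theorem~\ref{theo:nonrigid}, there exist $\delta\in(0,1/2)$ and $r_0$ such that $\nu_g\{\|r\xi\|\leq\delta\}\leq\varepsilon^2/4$ for $|r|\geq r_0$. By Markov's inequality, the set of $\xi$ such that $\|r_j\xi\|\leq\delta$ for at least half of the indices $j$ has measure at most $\varepsilon^2/2$. Outside this set, the product is at most $\cos^K(\pi\delta)$. It remains to take $K$ large.
\end{proof}

\section{Partial mixing}\label{sec:mixing}

\subsection{Correlations at large times}

\begin{proposition}\label{prop:mixing}
There exists $\alpha>0$ with the following property. If $A,B\subset Y_h$ are measurable and $\mathbf 1_B-\mu(B)$ has a continuous spectral measure, then
\[
\liminf_{t\to+\infty}\mu(A\cap T_{-t}B)\geq\alpha\,\mu(A)\,\mu(B).
\]
\end{proposition}

\begin{proof}
By the Perron--Frobenius theorem, $\theta^{-m}h_m$ tends to a positive multiple of $\ell$. Multiplying $h$ by a constant only rescales time, so we assume that $\theta^{-m}h_m\to\ell$. Let $W$ be the word read on the tiles of the fixed tiling $y\in Y_\ell$ which meet $[0,(R+1)\theta]$. We prove the statement with $\alpha=c_W\gamma$, where $c_W$ comes from Lemma~\ref{lem:occ}.

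Write $t=\tau_t\theta^n$ with $\tau_t\in[1,\theta)$. It is enough to consider a sequence of times along which $\tau_t$ tends to some $\tau\in[1,\theta]$. The notation $o(1)$ refers to this sequence. Let $\varepsilon>0$, and let $K$ be given by Corollary~\ref{cor:average} for $\mathbf 1_B-\mu(B)$. We fix a finite family of $K$-cubes as in Proposition~\ref{prop:cubes}, for this $\tau$. Let $k_*$ be their largest depth.

Let $f$ and $g$ be the conditional expectations of $\mathbf 1_A$ and $\mathbf 1_B$ on the level $n-k_*$. They take values in $[0,1]$, they tend to $\mathbf 1_A$ and $\mathbf 1_B$ in $L^2(\mu)$, and
\begin{equation}\label{eq:approx}
\mu(A\cap T_{-t}B)=\int f\cdot g\circ T_t\,d\mu+o(1).
\end{equation}

\emph{The contribution of one cube.} Let $(I_\epsilon)$ be a cube of the family, with depth $k$, type $(a,b)$ and edges $v_1,\dots,v_K$. Set $m=n-k$. Consider an occurrence of $W$ at level $n$ in a tiling of $Y_h$. The tile $I_\epsilon$ corresponds there to a supertile of level $m$ and label $a$, and its collar corresponds to an occurrence of $b$ at level $m$. After translation by $t$, the left end of the supertile has position
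\[
s_\epsilon=t-h_m\cdot V(I_\epsilon)
\]
with respect to this occurrence of $b$. One has $\theta^{-m}s_\epsilon\to s(I_\epsilon)$. By \eqref{eq:offset}, for $n$ large, the translated supertile lies inside the occurrence of $b$. Moreover,
\[
s_\epsilon=s_{\mathbf 0}+\epsilon_1r_1+\dots+\epsilon_Kr_K,\qquad r_j=-h_m\cdot v_j,
\]
and $|r_j|\to\infty$ because $\ell\cdot v_j\neq0$.

Both $f$ and $g$ are of level $m$. Let $F(q)$ be the value of $f$ at position $q$ in a supertile of level $m$ and label $a$. Let $G(q)$ be the value of $g$ at position $q$ in an occurrence of $b$ at level $m$. The integral of $f\cdot g\circ T_t$ over the $2^K$ supertiles coming from the cube is
\begin{equation}\label{eq:cube}
2^K\int_0^{h_m(a)}F(q)\,\overline G(q)\,dq,\qquad\text{where }\ \overline G(q)=2^{-K}\sum_\epsilon G(q+s_\epsilon).
\end{equation}

The number $\overline G(q)$ is the value of the function $\overline g=2^{-K}\sum_\epsilon g\circ T_{\epsilon_1r_1+\dots+\epsilon_Kr_K}$ at position $q+s_{\mathbf 0}$ in any occurrence of $b$ at level $m$. By Corollary~\ref{cor:average}, $\|\overline g-\mu(B)\|_2\leq\varepsilon+o(1)$. We apply Lemma~\ref{lem:occ} to $|\overline g-\mu(B)|^2$ and we get
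\begin{equation}\label{eq:G}
\frac1{h_m(a)}\int_0^{h_m(a)}|\overline G(q)-\mu(B)|^2\,dq\leq C^2\varepsilon^2+o(1).
\end{equation}
Here $C$ depends only on the finite set of types, and in particular not on $K$.

Similarly, we apply Lemma~\ref{lem:occ} to $|L^{-1}\int_0^Lf\circ T_u\,du-\mu(A)|^2$, at the positions $q\in[0,h_m(a)-L]$ of the letter $a$. Letting $n$ and then $L$ tend to infinity, the mean ergodic theorem gives
\begin{equation}\label{eq:F}
\frac1{h_m(a)}\int_0^{h_m(a)}F(q)\,dq=\mu(A)+o(1).
\end{equation}
By \eqref{eq:G}, \eqref{eq:F} and the Cauchy--Schwarz inequality, the quantity \eqref{eq:cube} is at least
\[
2^Kh_m(a)\,\bigl(\mu(A)\mu(B)-C\varepsilon-o(1)\bigr).
\]

\emph{Summing over the cubes.} The supertiles coming from the whole family have disjoint interiors, and their total length is at least $(\gamma-o(1))\theta^n$. On them, the values of $f\cdot g\circ T_t$ are the same in all the occurrences of $W$ at level $n$. We may assume that $C\varepsilon<\mu(A)\mu(B)$. By Lemma~\ref{lem:occ} and \eqref{eq:approx},
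\[
\mu(A\cap T_{-t}B)\geq c_W\gamma\,\bigl(\mu(A)\mu(B)-C\varepsilon\bigr)-o(1).
\]
Since $\varepsilon$ is arbitrary, the proposition is proved.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:main}]
Assume (1). For a tiling flow, Proposition~\ref{prop:mixing} applies to all sets $A,B$. For the subshift, we take $h=(1,\dots,1)$, the sets $A\times[0,1)$ and $B\times[0,1)$, and integer times. Let $g$ be the centered indicator function of $B\times[0,1)$. The image of $\nu_g$ modulo $1$ is the spectral measure of $\mathbf 1_B-\mu(B)$ for the shift. It is continuous, hence so is $\nu_g$, and the proposition applies again. In both cases, negative times are handled by exchanging $A$ and $B$. This proves (3).

By minimality, $\mu$ has full support, so (3) implies (2). A topologically mixing system has no non-constant continuous eigenfunction. Since eigenfunctions can be chosen continuous, (2) implies (1).
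\end{proof}

\subsection{Dendric subshifts and self-joinings}

Weak mixing can be checked with the criteria of \cite{FMN,CS}. We only need the following special case, which we deduce from Section~\ref{sec:spectral}.

\begin{lemma}\label{lem:prime}
Assume that $\theta$ has prime degree. If $e(\xi)$ is an eigenvalue of $(X_\sigma,T)$, then $\xi$ is rational, and its denominator divides $|\sigma^m(\omega)|$ for all large $m$.
\end{lemma}

\begin{proof}
Take $h=(1,\dots,1)$, so that $\lambda_m=|\sigma^m(\omega)|$ and $\xi$ is an eigenvalue of the flow. Then $\nu_f(\{\xi\})>0$ for some function $f$ of some level. Lemma~\ref{lem:mass} applied to $S=\{\xi\}$ shows that $\sum_m\|\xi\lambda_m\|^2<\infty$. By \eqref{eq:digit}, $\rho_m=0$ for $m$ large.

Let $\zeta\in\{\theta,\beta\}$. By \eqref{eq:B}, the bounded sequence $B_m(\zeta)-\xi C_\zeta\zeta^m$ is eventually geometric with ratio $\zeta$. It thus vanishes for $m$ large. The $\lambda_j$ being integers, $C_\beta$ is the conjugate of $C_\theta$. So $\xi=B_m(\theta)/(C_\theta\theta^m)$ belongs to $\Q(\theta)$ and is fixed by the embedding $\theta\mapsto\beta$. Such elements form a proper subfield of $\Q(\theta)$, which is $\Q$ since the degree is prime. The last assertion follows from $\|\xi\lambda_m\|\to0$.
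\end{proof}

Recall that a minimal subshift is \emph{dendric} if, for every legal word, the bipartite graph describing its two-sided extensions by letters is a tree.

\begin{proof}[Proof of Corollary~\ref{cor:dendric}]
If $\theta$ is a Pisot number, then the subshift is balanced on letters \cite{Ada03}, hence on all factors \cite[Theorem 1.1]{BC}.

Otherwise, $\theta$ is neither Pisot nor Salem, since Salem numbers have even degree at least $4$. By Lemma~\ref{lem:prime}, all the eigenvalues are roots of unity. They have continuous eigenfunctions, and an aperiodic minimal dendric subshift has no such eigenvalue other than $1$ \cite{BDDLP}. The subshift is thus weakly mixing, and Theorem~\ref{theo:main} applies. Balancedness on a non-empty factor would make its frequency, which lies in $(0,1)$, an additive eigenvalue \cite{BC}. This is excluded.
\end{proof}

The passage from partial mixing to self-joinings follows King's argument on joining rank \cite{King}.

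\begin{proof}[Proof of Corollary~\ref{cor:joinings}]
The subshift is linearly recurrent \cite{DHS}. So there exists $L$ such that every legal word of length $N$ occurs in every legal word of length $LN$, and has measure at most $L/N$. Fix $\delta>0$ such that $4L\delta\theta^n\leq|\sigma^n(a)|$ for all $n$ and $a$. By the pigeonhole principle, there exists $J$ with the following property. For every $n$ and any $J$ points of $X_\sigma$, two of these points have their origins in supertiles of level $n$ with the same label $a_n$, at positions which differ by some $t_n$ with $|t_n|\leq\delta\theta^n$.

Consider an ergodic joining of $J$ copies, and a point which is generic for it in both time directions. The same two coordinates $x,x'$ have the above property for infinitely many $n$. Let $\pi$ be their joint distribution, which is ergodic. The indices common to their two supertiles form an interval which contains $0$ and has length at least $|\sigma^n(a_n)|/2$. The empirical measures of $(x,x')$ on these intervals tend to $\pi$.

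If $t_n$ takes the same value infinitely often, then $\pi$ is carried by the graph of a power of $T$. Otherwise $|t_n|\to\infty$. Let $u,u'$ be legal words and let $N=|t_n|+|u|+|u'|$. For $n$ large, each legal word $w$ of length $N$ occurs in $\sigma^n(a_n)$ at least
\[
\frac{|\sigma^n(a_n)|}{2LN}\geq\frac{|\sigma^n(a_n)|}{2L^2}\,\mu([w])
\]
times. We sum over the words $w$ in which $u$ and $u'$ occur at prescribed positions differing by $t_n$. By Theorem~\ref{theo:main},
\[
\pi([u]\times[u'])\geq\frac1{2L^2}\liminf_n\mu([u]\cap T^{-t_n}[u'])\geq\frac{\alpha}{2L^2}\,\mu([u])\,\mu([u']).
\]
Thus $\mu\times\mu$ is absolutely continuous with respect to $\pi$. Since $\pi$ is ergodic, $\pi=\mu\times\mu$.

Finally, $J$ elements of the centralizer lying in distinct cosets of the powers of $T$ would define a graph joining which contradicts the first assertion.
\end{proof}

\subsection{Examples}

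\begin{example}
Let $\sigma\colon a\mapsto b,\ b\mapsto c,\ c\mapsto abbb$. Its characteristic polynomial $X^3-3X-1$ is irreducible, with roots close to $1.879$, $-1.532$ and $-0.347$. The word $bb$ is legal, so we can take $\omega=b$. The matrix has determinant $1$. Modulo any integer $q\geq2$, the sequence $(|\sigma^m(b)|)_m$ is therefore purely periodic, and it starts with $1$. The same holds for any power of $\sigma$. By Lemma~\ref{lem:prime}, the subshift is weakly mixing. It is thus partially mixing and topologically mixing.
\end{example}

\begin{example}[Self-similar and pseudo-Anosov flows]
The self-similar flow on $Y_\ell$ is weakly mixing whenever $\theta$ is not a Pisot number \cite{Sol}. It is therefore partially mixing as soon as $\theta$ is neither Pisot nor Salem, with no further condition.

Consider now a pseudo-Anosov map with orientable invariant foliations. A Markov partition identifies the translation flow along its unstable foliation, up to null sets, with such a self-similar flow, the expansion factor being a power of the dilatation (see \cite{Buf}). If the dilatation is neither a Pisot number nor a Salem number, this translation flow is partially mixing. Since the area has full support, it is also topologically mixing.
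\end{example}

\begin{remark}\label{rem:scope}
The expanding conjugate $\beta$ is used twice: in Section~\ref{sec:cubes}, through \eqref{eq:galois} and the continuity of $\Phi$, and in Lemma~\ref{lem:separation}. Our proof does not apply to Salem numbers. It does not apply either when $\theta$ is a Pisot number and a second expanding eigenvalue comes from another factor of the characteristic polynomial. In particular, it does not recover the two-letter case of \cite{KSS} in which both eigenvalues are integers. Among substitutions with an irreducible characteristic polynomial and at least two letters, the Pisot ones are balanced on letters and are not weakly mixing. For this class, the relation between weak mixing and topological mixing is thus settled except when $\theta$ is a Salem number.
\end{remark}

\end{document}
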